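\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{The Error Term in Counting on Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every translation surface in an $\SL_2(\R)$-invariant locus,
we expand the number of saddle connections of length at most $T$ as
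$cT^2+\sum_jB_jT^{1+\sigma_j}+O(T^{1+\eps})$, where each $B_j$ is almost
everywhere nonzero. The expansion holds uniformly in sectors. For every
locus of rank at least two, and so for every stratum in genus at least
two, infinitely many secondary terms occur. Hence square root
cancellation fails, and Yoccoz's conjecture on the absence of
complementary series is false.
\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to find the true size of the error in a counting
theorem of Eskin and Masur \cite{EM}, which we first review. Let $x$ be a
translation surface of area one. A {\em saddle connection} $\gamma$ on $x$
is a straight segment between singular points that meets no other singular
point. Its {\em holonomy vector} in $\R^2$ records its direction and its
length $|\gamma|$. Let $V(x)$ be the set of these vectors, and $N(T,x)$ the
number of them of length at most $T$.

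The group $G=\SL_2(\R)$ acts on each stratum of translation surfaces, and
$V(gx)=gV(x)$. By \cite{EMi,EMM}, every orbit closure $\cL$ is defined by
real linear equations in period coordinates and carries a natural ergodic
probability measure $\mu$. Following \cite{NRW} we call $(\cL,\mu)$ a {\em
locus}. One can also count cylinders, or any {\em configuration} $\cC$ in
the sense of \cite{EMZ}, with or without multiplicity. We write $V^\cC(x)$
for the resulting collection of vectors, and
$N^\cC(T,x,\varphi_1,\varphi_2)$ for the number of them in the sector
\[
S_{T,\varphi_1,\varphi_2}=\{re^{i\theta}:0\le r\le T,\
\varphi_1\le\theta\le\varphi_2\},\qquad 0<\varphi_2-\varphi_1\le2\pi .
\]
The notations $f\ll g$ and $f=O(g)$ mean $|f|\le Cg$. The constant may
depend on $\cL$, $\cC$ and any subscripts.

Eskin and Masur proved that $N(T,x)\sim\pi cT^2$ almost everywhere, and
Vorobets \cite{Vo} treated sectors. Nevo, R\"uhr and Weiss \cite{NRW}
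showed that for a.e.\ $x$,
\begin{equation}\label{eq:nrw}
N^\cC(T,x,\varphi_1,\varphi_2)=\frac c2(\varphi_2-\varphi_1)T^2
+O_{x,\varphi_2-\varphi_1}\bigl(T^{2(1-\kappa)}\bigr)
\end{equation}
with $\kappa=\frac{\lambda}{11(\lambda+1)}$. Here $\lambda$ is any number
below the size $\lambda_\cL\in(0,1]$ of the spectral gap of $\cL$. We know
of no later improvement for general loci, or for strata in genus at least
two. Our first result identifies the best $\kappa$, unless every
$\kappa<\frac12$ is admissible.

\begin{theorem}\label{thm:expansion}
For each locus and each configuration there is a sequence
$1-\lambda_\cL\ge\sigma_1>\sigma_2>\dots>0$, which is empty, finite, or
tends to $0$, with the following property. For $\mu$-a.e.\ $x$ there are
continuous functions $b_j(x,\cdot)$ such that for all $\eps>0$, all
$T\ge1$ and all sectors,
\begin{multline*}
N^\cC(T,x,\varphi_1,\varphi_2)=\frac c2(\varphi_2-\varphi_1)T^2\\
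+\sum_{\sigma_j>\eps}\bigl(b_j(x,\varphi_2)-b_j(x,\varphi_1)\bigr)
T^{1+\sigma_j}+O_{x,\eps}(T^{1+\eps}).
\end{multline*}
The coefficient $B_j(x)=b_j(x,2\pi)-b_j(x,0)$ of the full disc is nonzero
almost everywhere. It is an $L^2$ eigenfunction of the foliated Laplacian,
with eigenvalue $(1-\sigma_j^2)/4$.
\end{theorem}

We call the $\sigma_j$ the {\em exceptional exponents}. If there are none,
\eqref{eq:nrw} holds for every $\kappa<\frac12$. Otherwise it holds for
$\kappa=(1-\sigma_1)/2\ge\lambda_\cL/2$, and for discs it holds for no
larger $\kappa$.

For strata one would hope that there are no exceptional exponents. The
error would then be essentially the square root of the area, as in
Schmidt's theorem on generic lattices \cite{Sch}. This would follow from a
conjecture of Yoccoz \cite[Conj.~1.3]{Mag}, according to which the foliated
Laplacian of a stratum and of its congruence covers has no spectrum in
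$(0,\frac14)$. The question was raised in print in \cite{AG}, where
Teichm\"uller curves with small eigenvalues are also noted. We show that
this hope fails for every stratum in genus at least two.

The {\em rank} of $\cL$ is half the dimension of the image of its tangent
space in absolute cohomology \cite{Wr}. Let $\chi$ be the second Lyapunov
exponent of the Kontsevich--Zorich cocycle on this image, the first being
$1$. For a component of a stratum, the rank is the genus and $\chi$ is the
usual second exponent.

\begin{theorem}\label{thm:existence}
Suppose that $\cL$ has rank at least two, and count all saddle connections,
with or without multiplicity. Then there are infinitely many exceptional
exponents, and $\sigma_1\ge2\chi-1$.
\end{theorem}

\begin{corollary}\label{cor:strata}
Let $\cL$ be a component of a stratum in genus $g\ge2$.
\begin{enumerate}
\item For a.e.\ $x$ we have $N(T,x)-\pi cT^2\sim B_1(x)T^{1+\sigma_1}$,
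with $B_1(x)\ne0$ and $\sigma_1>0$. No finite truncation of the expansion
has error $O(T^{1+\eps})$ for all $\eps>0$.
\item The foliated Laplacian has infinitely many eigenvalues in
$(0,\frac14)$, and they accumulate at $\frac14$. In particular Yoccoz's
conjecture fails for $\cL$.
\item The best $\kappa$ for $N(T,x)$ is at most $1-\chi$. For hyperelliptic
components, this $\kappa$ and $\lambda_\cL$ tend to $0$ as $g\to\infty$.
\end{enumerate}
\end{corollary}

The corollary is immediate from the two theorems and the fact that
$\chi\to1$ for hyperelliptic components, due to Yu \cite{Yu} and Eskin,
Kontsevich, M\"oller and Zorich \cite{EKMZ}. By (2), the accumulation at
$\frac14$ that Avila and Gou\"ezel \cite{AG} could not exclude does occur.
By (3), no single $\kappa$ works for all strata. We do not determine the
value of $\sigma_1$, and we do not prove Theorem~\ref{thm:existence} for
other configurations.

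In \cite{NRW} it is also shown that, for a.e.\ $x$, \eqref{eq:nrw} holds on
the whole orbit $Gx$ with $\kappa=\frac{\lambda}{17(\lambda+1)}$. This
amounts to counting in sectors of ellipses, and is improved by the next
result.

\begin{theorem}\label{thm:ellipses}
For $\mu$-a.e.\ $x$ the following holds. Let $I\subset[0,2\pi]$ be an
interval, let $\varrho>0$ be a Lipschitz function on $[0,2\pi]$, and let
$A=\{re^{i\theta}:\theta\in I,\ 0\le r\le\varrho(\theta)\}$. Then for all
$\eps>0$ and $T\ge1$,
\[
|V^\cC(x)\cap TA|=c\operatorname{Area}(A)\,T^2
+O_{x,A,\eps}\bigl(T^{1+\sigma_1}+T^{4/3+\eps}\bigr).
\]
The term $T^{1+\sigma_1}$ is omitted if there is no exceptional exponent.
\end{theorem}

When $\cL$ is a closed orbit, secondary terms and the exponent $\frac43$ are
familiar from the theory of Eisenstein series; see \cite{BNRW}, and
\cite{BF} for counting in general Borel sets.

\subsection{Ingredients of the proofs}
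Instead of circle averages we use second moments of Siegel--Veech
transforms, which are finite by \cite{ACM,Bo}. A first power saving for the
variance is due to Athreya and R\"uhr, in the appendix of \cite{ACM}. As a
test function is dilated, its transform solves a wave equation, in the
manner of Lax and Phillips \cite{LP}. At very small scales the variance is
easy to bound, and the wave equation carries the bound to all scales. The
counting theorems then follow by dyadic decomposition, as in \cite{Sch}.

For Theorem~\ref{thm:existence} we deform the real parts of the periods by
a class $\xi$. A horizontal saddle connection $\gamma$ survives this
deformation, and its length changes at the constant rate $\xi(\gamma)$. An
even derivative of the counting function is therefore a sum of nonnegative
terms $\xi(\gamma)^q$. Saddle connections that wind around cylinders make
this sum too large to come from the tempered spectrum. That step resembles
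Beardon's proof that a cusp forces a critical exponent above $\frac12$
\cite{Be}. Taking $q$ large, in order to offset the time spent in compact
sets, is an idea from \cite{AG}. For a single pseudo-Anosov map, a link
between resonances and the action on cohomology was found in \cite{FGL}.

\section{Preliminaries}
Let $K=\{k_\theta\}$ be the group of rotations, and put
\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]

\subsection{The Siegel--Veech transform}
A {\em test function} is a bounded Borel function on $\R^2$ with compact
support. For such $f$ put $\widehat f(x)=\sum_{v\in V^\cC(x)}f(v)$ and
$f_T(v)=f(v/T)$.

\begin{theorem}[\cite{Ve}; \cite{ACM} for strata, \cite{Bo} for all loci]
\label{thm:sv}
There is $c>0$ such that every test function satisfies
$\int\widehat f\,d\mu=c\int f\,dv$ and $\widehat f\in L^2(\mu)$.
\end{theorem}

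Square integrability is stated in these papers for all saddle connections,
and that count dominates the others up to a constant. The number of saddle
connections in a given direction is bounded by the number of separatrices.
So there is $D$ such that each line through the origin contains at most $D$
elements of $V^\cC(x)$, counted with multiplicity. We set
\[
Sf=\widehat f-c\int f\,dv\ \in L^2_0(\mu).
\]
The map $S$ is $G$-equivariant. Suppose that $f_n\to f$ almost everywhere,
with a common bound and a common compact support. Then $Sf_n\to Sf$ in
$L^2$, by Theorem~\ref{thm:sv} and dominated convergence.

\subsection{The Casimir operator}
Let $\Omega=H^2+2(XY+YX)+1$, where $H,X,Y$ is the standard basis of the Lie
algebra of $G$. On functions on $\R^2$ it acts as $(r\partial_r+1)^2$. In a
unitary representation it is essentially self-adjoint on the smooth
vectors. On $K$-invariant functions on $\cL$, the {\em foliated Laplacian}
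is $(1-\Omega)/4$. By Bargmann's classification, $\Omega$ acts on a
nontrivial irreducible unitary representation by one of the following
scalars:
\begin{itemize}
\item a number $\le0$;
\item $\sigma^2$ with $0<\sigma<1$, for a complementary series, which has a
nonzero $K$-fixed vector;
\item $(k-1)^2$ with $k\ge2$ an integer, for a discrete series, whose
$K$-weights are $k,k+2,\dots$ or $-k,-k-2,\dots$.
\end{itemize}

\begin{theorem}[\cite{AG}, Main Theorem]\label{thm:ag}
The spectrum of $\Omega$ on $L^2_0(\mu)$ in $(0,1)$ consists of eigenvalues,
which can accumulate only at $0$.
\end{theorem}

If $\sigma^2$ is the largest of these eigenvalues then
$\lambda_\cL=1-\sigma$, and if there are none then $\lambda_\cL=1$. Let
$P_0$ be the spectral projection of $\Omega$ for $(-\infty,0]$. We define the
{\em exceptional exponents} to be those $\sigma_j\in(0,1)$ for which the
projection $P_j$ onto the $\sigma_j^2$-eigenspace satisfies $P_jS\ne0$.

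\subsection{Periods and the cocycle}\label{sec:periods}
This subsection is needed only in \S\ref{sec:cusp} and
\S\ref{sec:existence}. There we replace $\cL$ by a finite cover which is a
manifold. Counting functions are pulled back to the cover, so the results
of \S\ref{sec:variance} hold on it with the same exponents.

Let $\sa,\sbb$ be the relative cohomology classes of the real and imaginary
parts of the abelian differential. A period chart identifies $\cL$ locally
with
\[
\{(\sa,\sbb)\in E\times E:\langle\sa,\sbb\rangle=1\}.
\]
Here $E$ is a subspace of real relative cohomology, and
$\langle\cdot,\cdot\rangle$ is the intersection form, evaluated after the
projection $p$ to absolute cohomology. The measure $\mu$ is the cone measure
of Lebesgue measure on $E\times E$. The space $p(E)$ is symplectic
\cite{AEM}, of dimension twice the rank. Put
\[
E^0_x=\{\xi\in E:\langle\xi,\sa\rangle=\langle\xi,\sbb\rangle=0\}.
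\]
We identify cohomology groups along $G$-orbits by parallel transport. Then
$E^0$ is $G$-invariant, and $\chi$ is the top exponent on $p(E^0)$.

We use the norm $\|\xi\|_x=\sup_\gamma|\xi(\gamma)|/|\gamma|$ of \cite{AGY},
where $\gamma$ runs over saddle connections. It is continuous and
$K$-invariant, and $\|\xi\|_{a_tx}\le e^{|t|}\|\xi\|_x$. For a relative
cycle $\gamma$ put
\[
\|\gamma\|_x=\sup\{|\xi(\gamma)|:\xi\in E^0_x,\ \|\xi\|_x\le1\}.
\]
Let $\ell(x)$ be the length of a shortest saddle connection. Its superlevel
sets are compact. The next statement collects three known facts. Part (1)
is \cite[Thm.~5.1]{EM}. Part (2) is in \cite[\S6]{AG} and rests on
\cite{EM,At}. Part (3) is \cite[Prop.~4.3]{AG}, applied to the stable vector
$i\xi$, and rests on \cite{Fo}.

\begin{theorem}\label{thm:known}
Let $0<\delta<\frac14$ and $\Upsilon=\max(1,\ell^{-1-\delta})$.
\begin{enumerate}
\item A surface $x$ has $O_\delta(\Upsilon(x))$ saddle connections of
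length at most $2$.
\item For all $x$ and $t\ge0$,
$\int_0^1\Upsilon(a_tu_sx)\,ds\ll_\delta e^{-(1-2\delta)t}\Upsilon(x)+1$.
\item For each compact $\cK$ there is $t_0$ with the following property. If
$(a_sx)_{0\le s\le t}$ starts and ends in $\cK$ and spends time at least
$t_0$ in it, then $\|\xi\|_{a_tx}\le\frac12e^t\|\xi\|_x$ for all
$\xi\in E^0_x$.
\end{enumerate}
\end{theorem}

\section{Small eigenvalues and a variance estimate}\label{sec:variance}
\begin{lemma}\label{lem:local}
There is a finite function $\omega$, with $\omega(r)\to0$ as $r\to0$, such
that every test function supported in $\{r_1\le|v|\le r_2\}$ satisfies
\[
\|Sf\|_2^2\le\|\widehat f\|_2^2\le
\Bigl(Dc+\frac{r_2}{r_1}\,\omega(r_2)\Bigr)\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
Expand $|\widehat f|^2$ as a sum over pairs $(v,w)$. By Cauchy--Schwarz on
each line through the origin, the parallel pairs contribute at most
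$Dc\|f\|_2^2$ to the integral.

The expected counting measure of non-parallel pairs is symmetric,
$G$-invariant and locally finite. Write $w=tv^\perp/|v|^2+sv$, so that
$t=\det(v,w)$. The group $G$ acts simply transitively on each level set of
$t\neq0$ and preserves $dv\,ds$. So the measure has the form
$dv\,ds\,d\nu(t)$; compare \cite[Thm.~1.2]{ACM}. The pairs with
$1\le|v|\le2$, $|s|\le1$ and $|t|\le r^2$ form a bounded set. Hence
$\omega(r)=2\nu(\{0<|t|\le r^2\})$ is finite, and it tends to $0$ with $r$.

If $v$ and $w$ lie in the annulus, then $|t|\le r_2^2$ and $|s|\le r_2/r_1$.
Using $2|f(v)f(w)|\le|f(v)|^2+|f(w)|^2$ and symmetry, we see that the
non-parallel pairs contribute at most $(r_2/r_1)\omega(r_2)\|f\|_2^2$.
\end{proof}

\begin{theorem}\label{thm:variance}
For every test function $f$ we have $Sf=P_0Sf+\sum_{j\ge1}P_jSf$, and
\[
\|P_0Sf\|_2^2\le2Dc\,\|f\|_2^2,\qquad
P_jS(f_T)=T^{1+\sigma_j}P_jSf\quad(T>0,\ j\ge1).
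\]
\end{theorem}

\begin{proof}
By approximation we may assume that $f\in C_c^\infty(\R^2\setminus\{0\})$.
Put $w(\tau)=e^{-\tau}S(f_{e^\tau})$. Since $S$ is equivariant and
continuous on this space, $w$ is smooth and its values are smooth vectors.
Differentiation in $\tau$ amounts to applying $-(r\partial_r+1)$ to $f$.
Together with Lemma~\ref{lem:local}, this gives
\begin{equation}\label{eq:wave}
w''=\Omega w,\qquad
\limsup_{\tau\to-\infty}\|w(\tau)\|_2^2\le Dc\|f\|_2^2 .
\end{equation}

Let $P$ be the spectral projection for $[-M^2,-M^{-2}]\cup\{0\}$. Then
\[
Pw(\tau)=e^{i\tau\sqrt{-\Omega}}A_++e^{-i\tau\sqrt{-\Omega}}A_-+A_0+\tau A_1,
\]
where $A_0,A_1\in\ker\Omega$ and $A_\pm\perp\ker\Omega$. By \eqref{eq:wave},
$A_1=0$. Average $\|Pw(\tau)\|_2^2$ over $[-L,0]$ and let $L\to\infty$. The
cross term oscillates with frequencies at least $2/M$, so its average tends
to $0$. Thus
\[
\|A_+\|_2^2+\|A_-\|_2^2+\|A_0\|_2^2\le Dc\|f\|_2^2 .
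\]
It follows that $\|Pw(0)\|_2^2\le2Dc\|f\|_2^2$. Letting $M\to\infty$ gives
the bound on $P_0Sf$.

Next let $P$ project onto the eigenspace of an eigenvalue $\sigma^2$, with
$\sigma>0$. Then $Pw(\tau)=e^{\sigma\tau}A_++e^{-\sigma\tau}A_-$, and
\eqref{eq:wave} forces $A_-=0$. This says that
$PS(f_T)=T^{1+\sigma}PSf$.

It remains to show that $PS=0$ when $\sigma=k-1$ with $k\ge2$ an integer.
By ergodicity, the range of $P$ is then a sum of discrete series.
Differentiating the last identity gives $PS(r\partial_rf)=-kPSf$. The
complexified Lie algebra contains the vector field $z\partial_{\bar z}$, and
for $h\in C_c^\infty(0,\infty)$,
\[
z\partial_{\bar z}\bigl(h(r)e^{i(k-2)\theta}\bigr)
=\tfrac12\bigl(r\partial_r-(k-2)\bigr)\bigl(h(r)e^{ik\theta}\bigr).
\]
The weight $k-2$ does not occur in the range of $P$, so $PS$ kills the left
side. Therefore $(k-1)PS(he^{ik\theta})=0$. By conjugation the same holds for
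the weight $-k$. The closure of the image of $PS$ is thus a
subrepresentation with no vectors of weight $\pm k$, and so it is zero.
\end{proof}

Let $B$ denote the unit disc.

\begin{corollary}\label{cor:variance}
\begin{enumerate}
\item If $T\ge1$, $\eps>0$ and $f$ is supported in $\{r_0\le|v|\le T\}$, then
\[
\Bigl\|Sf-\sum_{\sigma_j>\eps}P_jSf\Bigr\|_2\ll_{\eps,r_0}T^\eps\|f\|_2 .
\]
\item If $f$ is the indicator of a sector of $B$ of angle $\eta$, then
$\|P_jSf\|_2^2\ll\eta^{1+\sigma_j}$.
\item If $h$ is a bounded Borel function with bounded support, then
\[
P_jS\bigl(h(r)e^{in\theta}\bigr)=(1+\sigma_j)
\Bigl(\int_0^\infty h(r)r^{\sigma_j}dr\Bigr)P_jS(\one_Be^{in\theta}).
\]
\item The function $P_jS\one_B$ is nonzero almost everywhere.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The term $P_0Sf$ is bounded by Theorem~\ref{thm:variance}. Let $f^{(i)}$
be the part of $f$ in $\{2^i\le|v|<2^{i+1}\}$. Rescale it to the annulus
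$\{1\le|v|\le2\}$ and apply Lemma~\ref{lem:local}. This gives
$\|\sum_{\sigma_j\le\eps}P_jSf^{(i)}\|_2\ll\max(1,2^{i\eps})\|f\|_2$. Now sum
over $i$.

(2) The sector lies in an ellipse of area $O(\eta)$ centered at the origin.
So for some $g\in G$ we have $f\circ g=h_\rho$, where $|h|\le\one_B$ and
$\rho\ll\eta^{1/2}$. Hence
$\|P_jSf\|_2=\rho^{1+\sigma_j}\|P_jSh\|_2
\le\rho^{1+\sigma_j}\|\widehat{\one_B}\|_2$.

(3) For $h=\one_{[0,T]}$ this is Theorem~\ref{thm:variance}. The general
case follows by linearity and approximation.

(4) The closure of the image of $P_jS$ is a nonzero sum of complementary
series, so it contains a nonzero $K$-fixed vector. Averaging over $K$, we
find a radial $f$ with $P_jSf\neq0$. By (3), $F=P_jS\one_B$ is not the zero
function. For a.e.\ $x$, the function $g\mapsto F(gx)$ is a weak
eigenfunction of the Laplacian on $K\backslash G$. It therefore agrees a.e.\
with a real analytic function, and its zero set is null or conull. The set
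of $x$ for which it is conull is $G$-invariant, and by Fubini its measure is
$\mu(\{F=0\})$. By ergodicity this measure is $0$.
\end{proof}

\section{Effective counting of saddle connections}\label{sec:counting}
We prove Theorem~\ref{thm:expansion} in three steps. Fix $0<\eps<1$. It is
enough to obtain the error $O(T^{1+2\eps})$ for a sequence of $\eps$ tending
to $0$.

\step{Step 1. The coefficients.}
For $0\le\varphi\le2\pi$ let $b_j(\cdot,\varphi)=P_jS\one_{S_{1,0,\varphi}}$.
By Corollary~\ref{cor:variance}(2) and Kolmogorov's continuity theorem, we
can choose versions of these functions such that, for a.e.\ $x$,
$b_j(x,\cdot)$ is H\"older of every exponent below $\sigma_j/2$. Extend them
by $b_j(x,\varphi+2\pi)=b_j(x,\varphi)+b_j(x,2\pi)$. Then $B_j=P_jS\one_B$,
and the assertions about $B_j$ follow from Corollary~\ref{cor:variance}(4).

For a polar rectangle $Q=(r,r']\times(\varphi,\varphi']$ put
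\begin{gather*}
M_x(Q)=c\operatorname{Area}(Q)+\sum_{\sigma_j>\eps}
\bigl(r'^{\,1+\sigma_j}-r^{1+\sigma_j}\bigr)
\bigl(b_j(x,\varphi')-b_j(x,\varphi)\bigr),\\
R_x(Q)=|V^\cC(x)\cap Q|-M_x(Q).
\end{gather*}
Both are finitely additive in $Q$. For each fixed $Q$,
Theorem~\ref{thm:variance} shows that $R_x(Q)$ is the value at $x$ of
$S\one_Q-\sum_{\sigma_j>\eps}P_jS\one_Q$, for a.e.\ $x$.

\step{Step 2. Dyadic rectangles.}
Fix an integer $J\ge2/\eps$. For $0\le i\le n$ and $0\le l\le Jn$, divide
$(1,1+2^n]\times(0,2\pi]$ into $2^i$ equal parts radially and $2^l$ equal
parts in angle. Let $\cD_n$ consist of all the rectangles of these $O(n^2)$
partitions. By Corollary~\ref{cor:variance}(1),
\[
\int\sum_{Q\in\cD_n}R_x(Q)^2\,d\mu(x)\ll_\eps n^24^{(1+\eps)n}.
\]
Divide by $n^44^{(1+\eps)n}$ and sum over $n$. The result is finite, so for
a.e.\ $x$ and all $n\geq1$,
\begin{equation}\label{eq:dyadic}
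\sum_{Q\in\cD_n}R_x(Q)^2\ll_{x,\eps}n^44^{(1+\eps)n}.
\end{equation}

\step{Step 3. All radii and all angles.}
Let $2^{n-1}<T\le2^n$. Consider $Q=(1,r]\times(0,\varphi]$, where
$r\le1+2^n$ is an integer and $\varphi\le 2\pi$ is a multiple of
$2\pi2^{-Jn}$. It is a disjoint union of $O(n^2)$ members of $\cD_n$. By
\eqref{eq:dyadic} and Cauchy--Schwarz, $R_x(Q)\ll_{x,\eps}n^32^{(1+\eps)n}$.

The functions $b_j(x,\cdot)$ in $M_x$ are H\"older of exponent $\eps/2$. So
$M_x(Q)$ varies by $O_{x,\eps}(2^n)$ as $(r,\varphi)$ ranges over one cell of
this grid. The count $|V^\cC(x)\cap Q|$ is monotone in $r$ and in $\varphi$.
Hence
\[
R_x\bigl((1,T]\times(0,\varphi]\bigr)\ll_{x,\eps}T^{1+2\eps}
\qquad\text{for all }\varphi\in[0,2\pi].
\]
Any sector is obtained from at most three such sets by addition and
subtraction, up to a part of the unit disc and boundary rays. These
contribute $O_{x,\eps}(1)$. \qed

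\section{Effective counting in star-shaped domains and ellipses}
\begin{proof}[Proof of Theorem~\ref{thm:ellipses}]
Let $x$ satisfy \eqref{eq:dyadic}. Take $n$ minimal with
$2^n\ge T\max\varrho$, and put $L=\lfloor2n/3\rfloor$. A {\em cell of level
$i$} is a member of $\cD_n$ from the partition with $l=i$. Since $\varrho$
is Lipschitz, $O(2^i)$ cells of level $i$ meet the boundary of $TA$.

Let $A^-$ be the union of the cells of level $L$ contained in $TA$, and
$A^+$ the union of those meeting $TA$. Their areas differ from that of $TA$
by $O(T^22^{-L})=O(T^{4/3})$. Write $A^\pm$ as a union of maximal cells. The
parent of a maximal cell meets the boundary of $TA$, so there are $O(2^i)$
maximal cells of level $i$. By \eqref{eq:dyadic} and Cauchy--Schwarz,
\[
R_x(A^\pm)\ll\sum_{i\le L}2^{i/2}n^22^{(1+\eps)n}\ll T^{4/3+2\eps}.
\]
The set $A^\pm$ is also a union of columns
$(1,r_i]\times(\varphi_i,\varphi_{i+1}]$, where the sequence $r_i$ is $O(T)$
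and has total variation $O(T)$. Summation by parts shows that the $j$th term
of $M_x(A^\pm)$ is $O(T^{1+\sigma_j}\sup|b_j(x,\cdot)|)$. Finally, the count
in $TA$ lies between the counts in $A^-$ and $A^+$, up to $O_x(1)$.
\end{proof}

\section{Control over the cusp}\label{sec:cusp}
From now on $\cL$ has rank at least two, and we count all saddle
connections. Compact sets are taken to be $K$-invariant. For such a set
$\cK$ and an even integer $q\ge2$, define
\[
W_q(T,\cK)=\int_\cK\ \sum_{|\gamma|\le T}
\frac{\|\gamma\|_x^q}{|\gamma|}\,d\mu(x),
\]
where $\gamma$ runs over the saddle connections of $x$. We bound $W_q$ from
below for every $q$, and from above for large $q$. Constants may depend on
$q$ and $\cK$.

\subsection{Winding around cylinders}
Cylinders are maximal. For a cylinder $\alpha$ we also write $\alpha$ for
its waist curve, and $|\alpha|$ for its circumference. If $\alpha$ is an
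oriented cylinder or saddle connection, $k_\alpha\in K$ is the rotation
taking its holonomy to the positive horizontal axis.

\begin{lemma}\label{lem:cylinders}
There is a compact set $\cK$ such that for all large $L$,
\[
\int_\cK\ \sum_{|\beta|\le L}\|\beta\|_x^q\,d\mu(x)\gg L^{q+1},
\]
where $\beta$ runs over the cylinders of $x$.
\end{lemma}

\begin{proof}
For a closed curve $\beta$, define $\beta^\sharp\in p(E^0_x)$ by
$\langle\eta,\beta^\sharp\rangle=\eta(\beta)$ for all $\eta\in p(E^0_x)$. We
claim that, for a.e.\ $x$,
\begin{equation}\label{eq:pairing}
\beta^\sharp(\alpha)\ne0\quad\text{for all non-parallel cylinders }
\alpha,\beta .
\end{equation}
Define $\beta^E\in p(E)$ in the same way, using $p(E)$ in place of
$p(E^0_x)$. It is constant in a chart, and
$\beta^\sharp=\beta^E+\sbb(\beta)\sa-\sa(\beta)\sbb$. Suppose that
$\beta^\sharp(\alpha)=0$ on a set of positive measure in the chart. Then
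\[
\beta^E(\alpha)\langle\sa,\sbb\rangle
+\sa(\alpha)\sbb(\beta)-\sbb(\alpha)\sa(\beta)=0
\]
identically on $p(E)\times p(E)$. The form $\langle\sa,\sbb\rangle$ has rank
at least $4$, while $\sa(\alpha)\sbb(\beta)-\sbb(\alpha)\sa(\beta)$ has rank
at most $2$. So the latter vanishes, which means that $\alpha$ and $\beta$
are parallel. There are countably many pairs of classes, and
\eqref{eq:pairing} follows.

Let $\cP$ be the space of pairs $z=(x,\alpha)$, where $\alpha$ is a cylinder
with holonomy $(r,0)$ and $1\le r\le2$. Give it the finite nonzero measure
\[
\int\Phi\,dm=\int\sum_{1\le|\alpha|\le2}\Phi(k_\alpha x,\alpha)\,d\mu(x).
\]
This measure is invariant under $u_s$. Indeed, the measure
$\int\sum_\alpha d\mu$ on all pairs is $G$-invariant, and holonomy maps it
equivariantly to a multiple of Lebesgue measure. Its conditional measures
$m_v$ can therefore be chosen with $g_*m_v=m_{gv}$. The measure $m$ is an
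average of the $m_{(r,0)}$, and $u_s$ fixes $(r,0)$.

Every surface has cylinders in a dense set of directions \cite{Mas}. By
\eqref{eq:pairing} we can measurably choose a non-horizontal oriented
cylinder $\beta=\beta(z)$ with $\beta^\sharp(\alpha)>0$. Fix a compact $\cK$,
a number $M$ and a set $\cP_0\subset\cP$ of positive measure on which
\[
x\in\cK,\qquad|\beta|\le M,\qquad|\sbb(\beta)|\ge1/M .
\]
Use flat coordinates $(X,Y)$. For $z\in\cP_0$ let $f_z\,dX+g_z\,dY$ be the
harmonic form on $x$ representing $\beta^\sharp$. Its $L^2$ norm is
uniformly bounded. Put $f_z=0$ for $z\notin\cP_0$.

Consider the space of pairs $(z,y)$, where $y$ is a point of the surface,
with the product of $m$ and area. The flow $u_s$ preserves this measure. It
also preserves the indicator of $\{y\in\alpha\}$. The inner product of that
indicator with $\Phi(z,y)=f_z(y)$ is
\[
\int_{\cP_0}\operatorname{height}(\alpha)\,\beta^\sharp(\alpha)\,dm>0 .
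\]
So $\Phi$ has a nonzero projection to the invariant functions. By von
Neumann's ergodic theorem, the Ces\`aro averages of
$(\Phi,\Phi\circ u_s)_{L^2}$ have a positive limit. Integrating by parts,
\begin{equation}\label{eq:vn}
\int_0^Ls\,(\Phi,\Phi\circ u_s)_{L^2}\,ds\gg L^2\qquad\text{for large }L .
\end{equation}

Suppose that $z$ and $u_sz$ lie in $\cP_0$, and regard $\beta_s=\beta(u_sz)$
as a cylinder on $x$. The flat coordinates on $u_sx$ are $(X+sY,Y)$. Taking
the wedge product of the two harmonic forms gives
\[
\beta^\sharp(\beta_s)=\langle\beta^\sharp,\beta_s^\sharp\rangle
=s\int_xf_z(y)f_{u_sz}(u_sy)\,dy+O(1).
\]
The left side is $O(\|\beta_s\|_x)$, because $\beta^\sharp$ has a lift of
bounded norm to $E^0_x$. By \eqref{eq:vn} and H\"older's inequality,
\[
\int_0^L\int_{\cP_0\cap u_{-s}\cP_0}\|\beta_s\|_x^q\,dm\,ds\gg L^{q+1}.
\]
For $s\le L$, the length of $\beta_s$ on $x$ is at most $M(1+L)$. Its
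vertical component is at least $1/M$ in absolute value, and its length on
$u_sx$ is at most $M$. So a given cylinder of $x$ equals $\beta_s$ only for a
set of $s$ of measure at most $2M^2$. Finally, each $x\in\cK$ has boundedly
many cylinders with $|\alpha|\le2$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:lower}
For this $\cK$ and all large $T$, we have $W_q(T,\cK)\gg T^q\log T$.
\end{proposition}

\begin{proof}
Say that $\gamma$ {\em spans} a cylinder if it lies in the cylinder and
joins its two boundary components. We first check that $\gamma$ spans at
most one cylinder of circumference less than $|\gamma|/2$.

Cutting such a cylinder along $\gamma$ gives a parallelogram on the left of
$\gamma$. Its vertices are singular. There is no singular point in its
interior, or inside the side opposite to $\gamma$. Suppose there are two
such parallelograms $\Pi$ and $\Pi'$. Rotate so that $\gamma=(|\gamma|,0)$,
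and let their other sides be $(s,h)$ and $(s',h')$, with $0<h\le h'$. Their
maps to the surface agree on the convex set $\Pi\cap\Pi'$. At height $h$
their cross-sections have length $|\gamma|$ and are displaced by
$|s-s'h/h'|<|\gamma|$. If the displacement is nonzero, then a top vertex of
$\Pi$ lies inside $\Pi'$ or inside its top side, which is impossible. So the
two cylinders are parallel and overlap, and hence they coincide.

Now let $x\in\cK$, and let $\alpha$ be a cylinder with $|\alpha|\le T/20$.
Its height is at most $1/\ell(x)=O(1)$. Fix a singular point on each
boundary component. These points are joined by spanning saddle connections
$\gamma_i$ in the classes $\gamma_0+i\alpha$, $i\in\Z$. For large $T$, at
least $T/(5|\alpha|)\ge4$ consecutive $\gamma_i$ have length in $(T/4,T]$.
Choose a unit vector $\xi\in E^0_x$ with $\xi(\alpha)=\|\alpha\|_x$. Summing
over these $i$,
\[
\sum_i\frac{\|\gamma_i\|_x^q}{|\gamma_i|}
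\ge\frac1T\sum_i|\xi(\gamma_0)+i\,\xi(\alpha)|^q
\gg T^q\,\frac{\|\alpha\|_x^q}{|\alpha|^{q+1}} .
\]
By the first paragraph, different cylinders give different saddle
connections. Partial summation and Lemma~\ref{lem:cylinders} now yield
\[
W_q(T,\cK)\gg T^q\int_1^{T/20}
\Bigl(\int_\cK\sum_{|\alpha|\le L}\|\alpha\|_x^q\,d\mu\Bigr)\frac{dL}{L^{q+2}}
\gg T^q\log T .\qedhere
\]
\end{proof}

\subsection{High moments}
\begin{proposition}\label{prop:upper}
For every $\eps>0$ there is an even $q$ such that
$W_q(T,\cK)\ll T^{q+\eps}$ for all compact $\cK$ and all $T\ge1$.
\end{proposition}

\begin{proof}
Take $\delta<\min(\eps/3,1/4)$, and let $\tau$ be large with
$e^{2\tau}\in\Z$. Fix $x$. The {\em intervals of level $n$} are those of the
partition of $[0,1)$ into equal parts $I=[s_I,s_I+e^{-2n\tau})$. Put
$x_I=a_{n\tau}u_{s_I}x$.

For the children $I'$ of $I$ we have $x_{I'}=a_\tau u_rx_I$, with
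$r\in e^{-2\tau}\Z\cap[0,1)$. The function $\Upsilon$ changes by a bounded
factor under $u_s$ for $|s|\le1$. So Theorem~\ref{thm:known}(2) gives
\[
\sum_{I'}\Upsilon(x_{I'})\le
Ce^{2\tau}\bigl(e^{-(1-2\delta)\tau}\Upsilon(x_I)+1\bigr),
\]
with $C$ independent of $\tau$. Fix $\tau$ with $2C\le e^{\delta\tau}$, and
let $\cK_0=\{\Upsilon\le e^\tau\}$. If $x_I\notin\cK_0$, the right side is at
most $e^{(1+3\delta)\tau}\Upsilon(x_I)$. If $x_I\in\cK_0$, it is at most
$e^\tau$ times this. Let $v(I)$ be the number of proper ancestors $I^*$ of
$I$ with $x_{I^*}\in\cK_0$. By induction on $n$,
\begin{equation}\label{eq:tree}
\sum_{I\text{ of level }n}e^{-\tau v(I)}\Upsilon(x_I)
\le e^{(1+3\delta)n\tau}\Upsilon(x).
\end{equation}

Let $I$ have level $n$. Suppose its ancestor of level $i<n$ is counted by
$v(I)$. Then for $t\in[i\tau,(i+1)\tau]$ the point $a_tu_{s_I}x$ lies in the
compact set $\{a_{t'}u_ry:y\in\cK_0,\ 0\le r\le1,\ 0\le t'\le\tau\}$. Apply
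Theorem~\ref{thm:known}(3) to consecutive groups of $N$ such time intervals,
where $N\tau\ge t_0$. Use the trivial bound for the remaining times. We get
\[
\|\xi\|_{x_I}\ll e^{n\tau}2^{-v(I)/N}\|\xi\|_x\qquad(\xi\in E^0_x).
\]
Choose an even $q$ with $2^{q/N}\ge e^\tau$.

Let $\gamma$ be a saddle connection with holonomy $(w_1,w_2)$, where
$|\gamma|\le e^{n\tau}$ and $-w_1/w_2\in I$. On $x_I$ it has length at most
$\sqrt2$. Hence $|\xi(\gamma)|\le\sqrt2\|\xi\|_{x_I}$, and so
$\|\gamma\|_x^q\ll e^{qn\tau}e^{-\tau v(I)}$. By Theorem~\ref{thm:known}(1)
there are $O(\Upsilon(x_I))$ such $\gamma$. Sum over $I$ using
\eqref{eq:tree}, and repeat for rotations of $x$ by multiples of $\pi/4$.
This gives
\[
\sum_{|\gamma|\le T}\|\gamma\|_x^q\ll T^{q+1+3\delta}\,\Upsilon(x)
\qquad(T\ge1).
\]
The proposition follows by summing over dyadic ranges of $|\gamma|$.
\end{proof}

\section{Existence of secondary terms}\label{sec:existence}
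We now prove Theorem~\ref{thm:existence}. If we count with multiplicity, put
$w_\gamma=1$. Otherwise let $1/w_\gamma$ be the number of oriented saddle
connections with the same holonomy as $\gamma$. In both cases
$w_\gamma$ is bounded above and below. Fix an even $q\geq2$ and a compact
set $\cK$.

\step{Step 1. Differentiating along horizontal saddle connections.}
Consider pairs $(x,\gamma)$ in which $\gamma$ is a horizontal saddle
connection pointing to the right. Define a measure $\Lambda$ on them by
\begin{equation}\label{eq:Lambda}
\int\Phi\,d\Lambda=\int\sum_\gamma\frac{w_\gamma}{|\gamma|}\,
\Phi(k_\gamma x,\gamma)\,d\mu(x).
\end{equation}

Take a period chart so small that one triangulation by saddle connections
persists on it, and extend it by scaling. Two surfaces of the chart with the
same $\sbb$ are related by a piecewise affine map that preserves the
vertical coordinate. They therefore have the same horizontal saddle
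connections. So the set where a given $\gamma$ is a horizontal saddle
connection has the form $\{\sbb\in Y_\gamma\}$, with
$Y_\gamma\subset\{\sbb(\gamma)=0\}$. For fixed $\sbb$ and almost every $\sa$,
two of them have the same holonomy only if they define the same functional
on $E$. Thus $w_\gamma$ is a.e.\ independent of $\sa$.

The holonomy of $\gamma$ is a linear coordinate on $E\times E$, and Lebesgue
measure is $K$-invariant. Pass to polar coordinates in this variable. The
Jacobian $|\gamma|$ cancels the denominator in \eqref{eq:Lambda}. So, up to
a constant, $\Lambda$ is the sum over $\gamma$ of $w_\gamma$ times the cone
measure of Lebesgue measure on $\{\sbb\in Y_\gamma\}$. Here Lebesgue measure
on the hyperplane is normalized by the functional $\sbb(\gamma)$.

Let $(\sa_0,\sbb_0)$ be the center of the chart, and let $e\in E$. Put
\[
\xi=\xi_e(\sbb)=\langle\sa_0,\sbb\rangle e-\langle e,\sbb\rangle\sa_0 ,
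\qquad\text{so that}\quad\langle\xi,\sbb\rangle=0 .
\]
Let $Z$ be the generator of the linear flow
$(\sa,\sbb)\mapsto(\sa+s\xi_e(\sbb),\sbb)$. This flow preserves $\sbb$, the
area, and Lebesgue measure in $\sa$. Hence it locally preserves both $\mu$
and $\Lambda$. Along it, $|\gamma|=\sa(\gamma)$ changes at the constant rate
$\xi(\gamma)$.

Let $U(r)=\max(2-r,0)^{q+1}$, so that $U^{(q)}(r)=(q+1)!\max(2-r,0)$. Let
$F\ge0$ be smooth with compact support in the chart. Integrating by parts
$q$ times, we find
\begin{equation}\label{eq:parts}
\int U^{(q)}(|\gamma|/T)\,\xi(\gamma)^qF\,d\Lambda
=T^q\int U(|\gamma|/T)\,Z^qF\,d\Lambda .
\end{equation}
The integrand on the left is nonnegative.

As $e$ runs over a basis of $E$, the vectors $\xi_e(\sbb)$ span
$\{\xi:\langle\xi,\sbb\rangle=0\}=E^0_x\oplus\R\sbb$, provided the chart is
small. Since $\sbb(\gamma)=0$, the sum $\sum_e\xi_e(\gamma)^q$ is comparable
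to $\|\gamma\|_x^q$, locally uniformly in $x$. Choose finitely many charts
and functions $F$ whose sum is at least $1$ on $\cK$. Let $I(T)$ be the sum
of the left side of \eqref{eq:parts} over these $F$ and over a basis of
vectors $e$. Then for some compact $\cK'$,
\begin{equation}\label{eq:compare}
W_q(T,\cK)\ll I(T)\ll W_q(2T,\cK').
\end{equation}

\step{Step 2. Applying the variance estimate.}
Put $\Psi=Z^qF$ and expand $\Psi(k_\theta x)=\sum_n\Psi_n(x)e^{in\theta}$.
Since $\Psi$ is smooth with compact support,
$\sum_n\|\Psi_n\|_\infty<\infty$. Every $\Psi_n$ has mean zero. For $n\ne0$
this follows from the $K$-invariance of $\mu$, and for $n=0$ from its
$Z$-invariance. Let $r_0>0$ be a lower bound for $\ell$ on the support of
$F$. By \eqref{eq:Lambda},
\[
\int U(|\gamma|/T)\,\Psi\,d\Lambda=\sum_n\int(Sh_n)\,\Psi_n\,d\mu,
\qquad
h_n(re^{i\theta})=\one_{r\ge r_0}\,\frac{U(r/T)}{r}\,e^{-in\theta}.
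\]
For $T\geq2$ we have $\|h_n\|_2\ll\sqrt{\log T}$, uniformly in $n$. If
exceptional exponents exist, then Corollary~\ref{cor:variance}(1) with
$\eps=\sigma_1$ gives
\begin{equation}\label{eq:general}
I(T)\ll T^{q+\sigma_1}\sqrt{\log T}.
\end{equation}

If there are only finitely many exceptional exponents, or none, we can say
more. By Theorem~\ref{thm:variance}, $\|P_0Sh_n\|_2\ll\sqrt{\log T}$. By
Corollary~\ref{cor:variance}(3), $P_jSh_n$ is the product of a vector
independent of $T$, with norm bounded uniformly in $n$, and the number
\[
\int_{r_0}^\infty U(r/T)r^{\sigma_j-1}dr
=T^{\sigma_j}\int_0^\infty U(r)r^{\sigma_j-1}dr+O(1).
\]
In this case there are therefore constants $A_j$ with
\begin{equation}\label{eq:finite}
T^{-q}I(T)=\sum_jA_jT^{\sigma_j}+O\bigl(\sqrt{\log T}\bigr).
\end{equation}

\step{Step 3. There are infinitely many exponents.}
Suppose not. Choose $\eps>0$ smaller than all the exceptional exponents.
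Take $q$ from Proposition~\ref{prop:upper} and $\cK$ from
Proposition~\ref{prop:lower}. By \eqref{eq:compare} we have
$T^{-q}I(T)\ll T^\eps$, so every $A_j$ in \eqref{eq:finite} vanishes. But
then
\[
\log T\ll T^{-q}W_q(T,\cK)\ll T^{-q}I(T)\ll\sqrt{\log T},
\]
which is false for large $T$. Note that the existence of at least one
exponent already follows with $q=2$, without Proposition~\ref{prop:upper}.

\step{Step 4. The Lyapunov exponent.}
Take $q=2$, let $\mu(\cK)>\frac34$, and fix $\eps>0$. By Oseledets' theorem,
for all large $t$ there is a set of $x$ of measure at least $\frac14$ on
which
\[
x\in\cK,\qquad a_tx\in\cK,\qquad
\|\xi\|_{a_tx}\ge e^{(\chi-\eps)t}\|\xi\|_x\quad
\text{for some nonzero }\xi\in E^0_x .
\]
By compactness there is $M$ with the following property. For $y\in\cK$, the
norm $\|\xi\|_y$ is at most a constant times the maximum of $|\xi(\gamma)|$
over saddle connections of length at most $M$ on $y$. Writing $v_\gamma$ for
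the holonomy of $\gamma$ on $x$, we conclude that
\[
e^{2(\chi-\eps)t}\ll\int_\cK\ \sum_{|a_tv_\gamma|\le M}\|\gamma\|_x^2\,d\mu(x).
\]
Replace $x$ by $k_\theta x$ and average over $\theta$. The set of $\theta$
with $|a_tk_\theta v_\gamma|\le M$ has measure $O(e^{-t}/|\gamma|)$, and it
is empty unless $|\gamma|\le Me^t$. So the right side is
$O(e^{-t}W_2(Me^t,\cK))$. By \eqref{eq:compare} and \eqref{eq:general}, this
is $O(e^{(1+\sigma_1)t}\sqrt t\,)$. Letting $t\to\infty$ and then $\eps\to0$
gives $2\chi\le1+\sigma_1$. \qed

\end{document}
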